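# The torus trick in contact geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the contact analogue of the Chernavskii–Edwards–Kirby deformation theorem in all dimensions. It follows that the group of contact homeomorphisms of a closed connected contact manifold is locally contractible, has continuous $C^0$-fragmentation, and has a simple identity component. We also prove that contact homeomorphisms preserve looseness of closed Legendrians, answering a question of Dimitroglou Rizell and Sullivan.

## 1. Introduction

Contact manifolds are coorientable, without boundary, and of dimension $2n+1\ge3$. A *contact homeomorphism* is a homeomorphism that is a uniform limit of contactomorphisms supported in a fixed compact set.

### Previous results

Literature other than [DRS] is cited from memory.

* Following Rosen–Zhang, Usher, Nakamura and Stokić, Dimitroglou Rizell and Sullivan [DRS] proved that a smooth image of a properly embedded Legendrian under a contact homeomorphism is Legendrian. They asked whether looseness is preserved, and gave a partial answer using augmentations.
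* In cosphere bundles, Asano, Ike, Kuo and Li [AIKL] proved $C^0$-rigidity of coisotropic submanifolds and of sheaf invariants of Legendrians.
* Serraille and Stojisavljević [SS] studied conjugacy classes and norms on groups of contact homeomorphisms. In particular, they proved that Sandon's spectral norm is $C^0$-locally bounded.

These results control particular invariants under $C^0$-limits. A more basic problem is whether a $C^0$-small contact map can be cut off, fragmented, or deformed to the identity while staying small. Cutting off a generating Hamiltonian gives no such control.

For ordinary homeomorphisms, the solution by Chernavskii and Edwards–Kirby [EK] is a foundation of topological manifold theory. Sullivan proved Lipschitz and quasiconformal versions, and Fathi a measure-preserving one. To my knowledge the contact problem has been open, as is the symplectic problem above dimension two. We solve the contact problem.

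### New results

Let $\mathbb H=\mathbb R^{2n}\times\mathbb R$ carry the contact form $\alpha=dz-\omega(v,dv)$, where $\omega$ is the standard symplectic form. Put $Q=[-\frac12,\frac12]^{2n+1}$. A *box* is an open set identified with $\operatorname{int}Q$ by a contactomorphism. Every point has arbitrarily small box neighbourhoods.

For an open set $U$, let $\mathrm{Cont}_0(U)$ consist of the time-one maps of contact isotopies compactly supported in $U$. Let $G(U)$ be the group of homeomorphisms that are uniform limits of such maps, with all the isotopies supported in one compact subset of $U$.

A *$C^0$-contact embedding* is an open topological embedding that, near each point, is a uniform limit of contact embeddings. Spaces of maps have the compact-open topology.

**Theorem A (extension and fragmentation).** *Let $U$ be open in a contact manifold $M$, let $K\subset U$ be compact, and let $B_1,\dots,B_N\subset U$ be boxes covering $K$. There are a neighbourhood $\mathcal N$ of the inclusion among $C^0$-contact embeddings $U\to M$ and continuous maps $g_i:\mathcal N\to G(B_i)$, sending the inclusion to the identity, such that*
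$$h=g_1(h)\cdots g_N(h)\quad\text{on a neighbourhood of }K.$$
*This neighbourhood, and compact subsets of $B_i$ supporting $g_i(h)$, can be chosen independently of $h$.*

For closed $M$, let $\mathcal H(M)$ be the group of homeomorphisms that are $C^0$-contact embeddings. Taking closures in $\mathrm{Homeo}(M)$, we have
$$G(M)=\overline{\mathrm{Cont}_0}(M)\subset\overline{\mathrm{Cont}}(M)\subset\mathcal H(M).$$

**Theorem B.** *Let $M$ be any closed connected contact manifold.*

1. *All three groups are locally contractible.*
2. *$\overline{\mathrm{Cont}_0}(M)$ is open in the other two and is their identity component. In particular, the local and global definitions of a contact homeomorphism agree near the identity.*
3. *$\overline{\mathrm{Cont}_0}(M)$ is a simple group.*
4. *Suppose contactomorphisms $\Phi_k$ converge uniformly to a homeomorphism $\Phi$, and let $\varepsilon>0$. For all large $k$, there is a smooth contact isotopy $(\phi_t)_{t\ge0}$ that starts at $\Phi_k$, stays $\varepsilon$-close to $\Phi$, and converges uniformly to $\Phi$.*

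Part 3 contrasts with the theorem of Cristofaro-Gardiner, Humilière and Seyfaddini that $\overline{\mathrm{Ham}}(S^2)$ is not simple.

**Theorem C.** *Let $\Lambda$ be a closed connected Legendrian in a contact manifold of dimension at least five. Let $\Phi$ be a contact homeomorphism such that $\Phi(\Lambda)$ is smooth. Then $\Lambda$ is loose if and only if $\Phi(\Lambda)$ is loose.*

The factors in Theorem A need not be smooth when $h$ is smooth. Also, I do not decide whether $\Lambda$ and $\Phi(\Lambda)$ are always contactomorphic.

The proof of Theorem A follows the plan of Kirby's torus trick, with quotients of the Heisenberg group in place of tori. We pull a small embedding back to the walls of a periodic tiling and fill in the tiles. We then cut off the resulting bounded homeomorphism using commutators with contact dilations. Theorem C has an independent proof, given in §7.

## 2. Preliminaries

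### The Heisenberg group

Give $\mathbb H$ the product
$$(v,z)(v',z')=(v+v',\,z+z'+\omega(v,v')).$$
Left translations $L_a$ are affine maps preserving $\alpha$ and the *vertical* direction $\partial_z$. The dilations $\delta_t(v,z)=(tv,t^2z)$ are both automorphisms and contactomorphisms. The cube $Q$ is a fundamental domain for the left action of the subgroup $\mathbb Z^{2n+1}$.

Let $d$ be the distance of the left-invariant metric $|dv|^2+\alpha^2$. Write $S(r)$ for the closed $r$-neighbourhood of a set $S$, and put $\|f\|=\sup_x d(f(x),x)$. For $t\le1$ the map $\delta_t$ is $t$-Lipschitz, so
$$\|\delta_tf\delta_t^{-1}\|\le t\|f\|.\tag{1}$$

### Standard facts

Contact vector fields can be cut off by cutting off their Hamiltonians. For connected $O$, the group $\mathrm{Cont}_0(O)$ is transitive on ordered pairs of distinct points. For any open cover $\{O_i\}$ of $O$, it is generated by the groups $\mathrm{Cont}_0(O_i)$. This is smooth fragmentation [Ba, p. 148], which gives no $C^0$-control.

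Suppose open embeddings $f_j$ converge locally uniformly to an open embedding $f$ on $O$. By degree theory, each compact subset of $f(O)$ eventually lies in $f_j(O)$, and $f_j^{-1}\to f^{-1}$ uniformly on it.

The one substantial input to Theorem A is the relative, $C^0$-dense local h-principle for contact immersions ([G, §3.4.3]; [EM, §§15.2, 16.1]).

**Gromov's theorem.** *Let $(X,\alpha)$ and $(X',\alpha')$ be contact manifolds of equal dimension. Let $\Sigma\subset X$ be a compact polyhedron of positive codimension, with a subpolyhedron $\Sigma_0$. Suppose $\iota_0:X\to X'$ is covered by a fibrewise isomorphism $TX\to TX'$ that pulls $\alpha',d\alpha'$ back to $\alpha,d\alpha$ and equals $d\iota_0$ near $\Sigma_0$. Then some neighbourhood of $\Sigma$ has an immersion into $X'$ that preserves the contact structures, equals $\iota_0$ near $\Sigma_0$, and is as $C^0$-close to $\iota_0$ as desired.*

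### Admissible embeddings

We need a class of maps that is both local and closed under limits. Call an open topological embedding $f$ between contact manifolds *admissible* if
$$fG(O)f^{-1}=G(f(O))$$
for every open subset $O$ of its domain. Contact embeddings are admissible. Restrictions, compositions and inverses of admissible embeddings are admissible.

A diagonal argument gives the following.

$(*)$ If $O'\Subset O$ and a homeomorphism $g$ is a uniform limit of elements of $G(O')$, then $g\in G(O)$.

**Lemma 1.** *An open embedding $f$ is admissible if (a) it is a locally uniform limit of admissible embeddings, or (b) it is admissible near every point. In particular, $C^0$-contact embeddings are admissible.*

*Proof.* Let $g\in G(O)$. Choose $O'\Subset O''\Subset O$ such that $O'$ contains a common compact support of isotopies whose time-one maps approximate $g$. It suffices to show $fgf^{-1}\in G(f(O))$, since the same argument applies to $f^{-1}$.

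(a) If $f_j\to f$, then $f_jgf_j^{-1}\in G(f_j(O'))\subset G(f(O''))$ for large $j$. These maps converge uniformly to $fgf^{-1}$. Apply $(*)$.

(b) Smooth fragmentation gives $f\psi f^{-1}\in G(f(O'))$ for all $\psi\in\mathrm{Cont}_0(O')$. Let $\psi\to g$ and apply $(*)$. ∎

**Lemma 2.** *A compactly supported admissible homeomorphism $f$ of a box $B$ lies in $G(B)$.*

*Proof.* Choose dilates $B''\Subset B'\Subset B$ of $B$ with $\operatorname{supp}f\subset B''$. For $0<t\le1$, choose $\theta_t\in\mathrm{Cont}_0(B')$ equal to $\delta_t$ on $B''$. Then $(f\theta_tf^{-1})\theta_t^{-1}\in G(B')$. This map equals $f\delta_tf^{-1}\delta_t^{-1}$, which tends to $f$ as $t\to0$. Apply $(*)$. ∎

A construction is called *canonical* if it is defined for all inputs sufficiently close to the inclusion, is continuous, and takes the inclusion to the inclusion. A set is *fixed* if it does not depend on the input.

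## 3. Filling a cube

Our filling will have a singular point. We first show that such a point is harmless, by moving it away with an arbitrarily small perturbation.

**Lemma 3 (points are removable).** *An open embedding $F$ that is admissible away from one point is admissible.*

*Proof.* By locality, assume that $F:U\to\mathbb H$, where $U$ is a Euclidean ball about the exceptional point $0$, and that $F(0)=0$.

Call a germ *stable* if it is the germ of an element of $G(\mathbb H)$. Stable germs are admissible and closed under composition and inversion. They include all germs of left translations and dilations.

*Step 1. Let $O$ be connected and open. Two stable germs with distinct sources in $O$ and distinct targets in $O$ are realized by one element of $G(O)$.*

By transitivity on pairs, it suffices to realize a stable germ fixing a point, say $0$, inside an arbitrarily small neighbourhood $O$ of that point. Represent it by $g\in G(O_1)$ with $O_1$ bounded. Choose $\theta\in\mathrm{Cont}_0(O)$ equal to $\delta_{1/2}$ near $0$. For large $j$, the contactomorphism $c=\theta^{-j}\delta_{1/2}^j$ maps $O_1$ into $O$, and it is the identity near $0$. Thus $cgc^{-1}\in G(O)$ has the required germ.

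*Step 2. We may assume that $F$ has stable germs away from $0$.*

Fix $a\in U\setminus\{0\}$. The map $e=L_{F(a)}^{-1}FL_a$ fixes $0$ and is admissible near $0$. So it suffices to treat
$$e^{-1}F=L_a^{-1}F^{-1}L_{F(a)}F$$
on a smaller ball. For small $y\ne0$, Step 1 realizes the germ of $L_{F(a)}$ at $F(y)$ by some $\psi\in G(F(U\setminus\{0\}))$. Since $F^{-1}\psi F\in G(U\setminus\{0\})$, the germ of $e^{-1}F$ at $y$ is stable.

*Step 3. Creating and cancelling singular points.*

Let $F_0$ be the germ of $F$ at $0$. Call a point *positive* for an embedding if its germ there is $sF_0s'$ with $s,s'$ stable. Call it *negative* if the germ is $sF_0^{-1}s'$.

A *dipole in $O$* is a homeomorphism compactly supported in $O$, with two marked points in $O$, one positive and one negative, and with stable germs elsewhere. If $\psi\in\mathrm{Cont}_0(F(U))$ moves $0$, then $F^{-1}\psi F$ is a dipole. Conjugating by dilations and translations gives a dipole in any nonempty open set.

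Suppose an embedding $f$ has a positive point $x$ and a negative point $y\neq x$ in a connected open set $O$, and has stable germs elsewhere in $O$. Take a dipole $b$ in $f(O)$. Write the germ of $f$ at $x$ as $s_1F_0s_2$, and the germ of $b$ at its negative point as $s_3F_0^{-1}s_4$.

By Step 1, there is $\phi\in G(f(O))$ with germ $s_4^{-1}s_1^{-1}$ at $f(x)$, and with the analogous germ taking $f(y)$ to the positive point of $b$. Then $b\phi f$ has stable germs throughout $O$. It equals $f$ outside a compact subset of $O$ and maps $O$ onto $f(O)$.

*Step 4. Approximation.*

Fix a smaller concentric ball $U'\Subset U$ and a radial segment in $U$ from $0$ to a point outside $\overline{U'}$. Subdivide it into steps shorter than $\varepsilon$. At the subdivision points other than $0$, place dipoles $b_1,\dots,b_m$ in disjoint balls of radius less than $\varepsilon$. These balls should miss $0$, and the last should miss $\overline{U'}$.

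The embedding $Fb_1\cdots b_m$ has positive points $x_0=0,x_1,\dots,x_m$, negative points $y_1,\dots,y_m$, and stable germs elsewhere. Since the dimension is at least three, we can join $x_{i-1}$ to $y_i$ by disjoint arcs of diameter $O(\varepsilon)$ that miss $x_m$. Apply Step 3 in disjoint thin neighbourhoods of these arcs.

The resulting embedding has stable germs on $U'$, so it is admissible there. It is $F$ precomposed with a homeomorphism moving points by $O(\varepsilon)$, because each of the two rounds of modifications takes place in disjoint sets of that size. Let $\varepsilon\to0$ and apply Lemma 1. ∎

The next lemma is a canonical Schoenflies theorem. Its proof adapts Edwards's wrapping construction (see [Si]).

**Lemma 4.** *Fix an open neighbourhood $C$ of $\partial Q$. To admissible embeddings $u:C\to\mathbb H$ one can canonically assign embeddings $\bar u:Q\to\mathbb H$ that equal $u$ near $\partial Q$ and are admissible on $\operatorname{int}Q$.*

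*Proof.* Let $T=\delta_\lambda$ with $\lambda<1$. Define $\ell(\delta_{\lambda^s}x)=s$ for $x\in\partial Q$, and $\ell(0)=\infty$. Then $Q=\{\ell\ge0\}$ and $\ell\circ T=\ell+1$. Take $\lambda$ so close to $1$ that $\{0\le\ell\le20\}\subset C$.

Cutting off the dilation flow gives a contactomorphism $\theta$ equal to the identity on $\{\ell\le8\}$ and to $T$ on $\{\ell\ge9\}$. Then $\tau=T\theta^{-1}$ equals $T$ on $\{\ell\le8\}$ and the identity on $\{\ell\ge10\}$.

For $u$ close to the inclusion, define $\tau_u$ to be $u\tau u^{-1}$ on $\{1\le\ell\le13\}$ and the identity on $\{\ell\ge11\}$. The definitions agree on the overlap. The map is injective on each piece and uniformly close to $\tau$, so it is injective.

Consequently $T_u=\tau_u\theta$ is an admissible embedding of $\{\ell>1\}$ into itself. It is close to $T$, and
$$T_u=T\ \text{ on }\{\ell\ge10\},\qquad T_uu=uT\ \text{ on }\{2\le\ell\le7\}.\tag{2}$$
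Set $\bar u=u$ on $\{0\le\ell<7\}$, set $\bar u(0)=0$, and set
$$\bar u=T_u^{\,j}uT^{-j}\quad\text{on }E_j=\{j+2<\ell<j+7\},\qquad j\ge0.$$
These definitions are compatible by (2).

For $u$ close to the inclusion, $\bar u(E_9)\subset\{\ell>10\}$. Hence
$$\bar u|_{E_j}=T^{j-9}(\bar u|_{E_9})T^{9-j}\qquad(j\ge9).$$
Thus finitely many compositions control all of $\bar u$. Since $T$ is a contraction, $\bar u$ depends continuously on $u$ in the uniform topology. It is the inclusion when $u$ is.

The same formula shows that $|\ell\circ\bar u-\ell|<1$ on $Q\setminus\{0\}$ for $u$ close enough to the inclusion. This gives continuity at $0$. It also shows that two nonzero points with the same image lie in a common $E_j$ or in $\{0\le\ell<7\}$, and therefore coincide. So $\bar u$ is an embedding. On $\operatorname{int}Q$ it is admissible away from $0$, and Lemma 3 finishes the proof. ∎

## 4. Cutting off a bounded homeomorphism

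**Lemma 5.** *Let $K\subset\mathbb H$ be compact and $0<\eta<1$. There are $\varepsilon>0$ and a continuous assignment $f\mapsto g$, from admissible homeomorphisms of $\mathbb H$ with $\|f\|<\varepsilon$ to admissible homeomorphisms of $\mathbb H$, that fixes the identity and satisfies:*

*(a) $g=f$ on $K(\eta/2)$.*

*(b) If $f$ is supported in a closed set $S$ with $\delta_tS\subset S$ for $0<t\le1$, then $g$ is supported in $K(\eta)\cap S(\eta)$.*

*Proof.* Put $f_s=\delta_{16^{-s}}f\delta_{16^{-s}}^{-1}$. By (1), $\|f_s\|\le16^{-s}\|f\|$. We will interpolate from $f_j$ to $f_{j+1}$ across the $j$-th of a sequence of shells around $K$. Put
$$r_j=\eta(1-2^{-j-1}),\qquad w_j=r_{j+1}-r_j=\eta2^{-j-2},$$
and write $K_{j,c}=K(r_j+cw_j)$ and $K_j=K_{j,0}$.

*Cut-off dilations.* Let $\zeta$ generate the flow $\delta_{16^{-s}}$. By mollification, choose smooth functions $\chi_j$ equal to $0$ on $K_{j,0.4}$ and to $1$ off $K_{j,0.6}$, with first derivatives $O(2^j)$ and second derivatives $O(4^j)$. Let $\zeta_j$ be the contact vector field with Hamiltonian $\chi_j\alpha(\zeta)$.

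On $K(2)$ we have $|\zeta_j|=O(2^j)$ and $|\nabla\zeta_j|=O(4^j)$. Outside $K(\eta)$ it equals $\zeta$, whose forward flow contracts the metric. Let $m_j=m4^j$, and let $\psi_j$ be the time-$1/m_j$ map of $\zeta_j$. For a sufficiently large integer $m$, independent of $j$:

* $\psi_j$ is $2$-Lipschitz, by Gronwall's inequality;
* for times $|t|\le1/m_j$, the flow moves points of $K(\eta)$ by at most $w_j/100$.

In particular, $\psi_j$ is the identity on $K_{j,0.4}$, and $\psi_j^{\pm1}=(\delta_{16^{-1/m_j}})^{\pm1}$ off $K_{j,0.7}$.

*Commutators.* Take $\varepsilon=\eta/(1200m)$. For $0\le i<m_j$ and $s=j+i/m_j$, define
$$a_{j,i}=\psi_jf_s\psi_j^{-1}f_s^{-1},\qquad b_j=a_{j,m_j-1}\cdots a_{j,0}.$$
The Lipschitz bound gives $\|a_{j,i}\|\le3\cdot16^{-j}\varepsilon$. Therefore $b_j$ and all its partial products move points by at most
$$3m4^{-j}\varepsilon\le w_j/100.\tag{3}$$
The same bound holds for $f_s$ when $s\ge j$.

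It follows that $a_{j,i}$ is the identity on $K_{j,0.3}$ and equals $f_{s+1/m_j}f_s^{-1}$ off $K_{j,0.8}$. By (3), the product telescopes off $K_{j,0.9}$. Thus
$$b_j=\mathrm{id}\ \text{ on }K_{j,0.3},\qquad b_j=f_{j+1}f_j^{-1}\ \text{ off }K_{j,0.9}.\tag{4}$$

*The limit.* Let $g_j=b_{j-1}\cdots b_0f$, with $g_0=f$. These are admissible homeomorphisms depending continuously on $f$. By (3), they converge uniformly, and uniformly in $f$, to a continuous map $g$. So $g$ depends continuously on $f$, and it is the identity when $f$ is.

Induction using (4) gives $g_j=f_j$ off $K_j$. Hence $g$ is the identity outside the open set $\bigcup_jK_j$. It also follows that $g_j(K_j)=f_j(K_j)$. This set lies in $K_{j,0.3}$, and it contains $K_{j-1}$ when $j\geq1$.

Every $b_i$ with $i\ge j$ fixes $K_{j,0.3}$ pointwise, so $g=g_j$ on $K_j$. Therefore $g$ maps $\bigcup_jK_j$ bijectively onto itself. It is a compactly supported continuous bijection, hence a homeomorphism. It is admissible by Lemma 1(a). Taking $j=0$ gives (a).

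For (b), each $f_s$ is supported in $S$. If $x\in K(\eta)\setminus S(\eta)$, then neither $x$ nor $\psi_j^{-1}(x)$ lies in $S$. So $f$ and all the $a_{j,i}$ fix $x$. ∎

## 5. The torus trick

**Proposition 6.** *Let $\sigma\subset\mathbb H$ be a compact convex polytope whose affine span contains no vertical line. Let $\partial\sigma$ be its relative boundary. Fix open sets $U\supset\sigma$, $A\supset\partial\sigma$ and $O\supset\sigma\setminus\partial\sigma$, with $A\subset U$.*

*To admissible embeddings $h:U\to\mathbb H$ with $h|_A=\mathrm{id}$, one can canonically assign admissible homeomorphisms $g$ of $\mathbb H$ that are supported in a fixed compact subset of $O$ and equal $h$ on a fixed neighbourhood of $\sigma$.*

*Proof. Step 1: a slab.* After a left translation, $0$ lies in the relative interior of $\sigma$. Let $P$ be the span of $\sigma$. Choose a coordinate subspace $V\subset\mathbb R^{2n}$ complementary to the projection of $P$. Then $W=V\times\mathbb R$ is a subgroup of $\mathbb H$, and $\mathbb H=P\oplus W$ as vector spaces.

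Let $p:\mathbb H\to P$ be the linear projection. It is invariant under left translation by $W$, and $p\circ\delta_t=tp$. Define
$$\nu(x)=\inf\{t>0:p(x)\in t\sigma\}.$$
This is a Lipschitz function of the coordinate $v$, so it is $d$-Lipschitz. It is $W$-invariant and satisfies $\nu\circ\delta_t=t\nu$. Moreover,
$$\{\nu\le1\}=W\cdot\sigma,\qquad\partial\sigma=\sigma\cap\{\nu=1\}.$$
If $\sigma$ is a point, then $W=\mathbb H$ and $\nu=0$.

Choose $0<\kappa<\frac12$ such that $\sigma'=\sigma\cap\{\nu\ge1-2\kappa\}$ lies in $A$. Choose $\beta>0$ such that the Euclidean $\beta$-neighbourhoods of $\sigma$ and $\sigma'$ lie in $U$ and $A$, respectively. Put $S=\{\nu\le1-\kappa\}$.

*Step 2: a tiling.* Tile $\mathbb H$ by the polytopes $\delta_r(\gamma Q)$, for $\gamma\in\mathbb Z^{2n+1}$. They are mutually isometric, with diameter $O(r)$.

Call a tile *active* if it meets $\{\nu\le1-2\kappa\}$. Let $Y$ be the union of the active tiles, and $Y_0$ the union of the finitely many active tiles meeting $\sigma$. Fix $r$ so small that $Y\subset S$ and $|x-p(x)|<\beta$ on $Y_0$.

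For a large integer $q$, the group
$$\Gamma=W\cap\delta_r(q\mathbb Z^{2n+1})$$
is a cocompact lattice in $W$ whose translates of $Y_0$ are pairwise disjoint. It permutes the active tiles with finitely many orbits. Let $E$ be the union of $\Gamma Y_0$ and the boundaries of all active tiles.

*Step 3: an immersion.* The form $\alpha$, the left-invariant framing and the map $p$ descend to $X=\Gamma\backslash\mathbb H$. A neighbourhood of $Y_0$ embeds in $X$. Interpolating linearly there gives a map $\iota_0:X\to\mathbb H$ that is the identity near $Y_0$ and satisfies $|\iota_0-p|<\beta$.

Cover $\iota_0$ by the bundle map that matches the left-invariant framings. This map preserves $\alpha$ and $d\alpha$, and equals $d\iota_0$ near $Y_0$.

Since $\Gamma$ acts affinely, the boundaries of the active tiles project to a compact polyhedron of codimension one in $X$. Apply Gromov's theorem to it, relative to its intersection with $Y_0$. Extend by the identity over $Y_0$ and lift to $\mathbb H$.

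We obtain a $\Gamma$-invariant contact immersion $\iota$ of an invariant neighbourhood $\Omega\subset\{\nu<1\}$ of $E$. It is the identity near $Y_0$ and satisfies $|\iota-p|<\beta$. Hence
$$\iota(\Omega)\subset U,\qquad\iota\bigl(\Omega\cap\{\nu\ge1-2\kappa\}\bigr)\subset A.\tag{5}$$
All choices so far are independent of $h$.

*Step 4: pulling back $h$.* By cocompactness, choose $\rho>0$ such that $E(4\rho)\subset\Omega$ and $\iota$ is injective on every $3\rho$-ball centred in $E(\rho)$. For $h$ sufficiently close to the inclusion and $x\in E(\rho)$, there is a unique point $\hat h(x)$ with
$$\iota(\hat h(x))=h(\iota(x)),\qquad d(\hat h(x),x)<\rho.$$
The map $\hat h$ is canonical and commutes with $\Gamma$.

It is injective. Indeed, $\hat h(x)=\hat h(y)$ implies $d(x,y)<2\rho$ and $\iota(x)=\iota(y)$, so $x=y$. Locally $\hat h=\iota^{-1}h\iota$, so it is admissible on the interior of $E(\rho)$. It equals $h$ on $Y_0$ when $h$ is close enough to the inclusion. By (5), it fixes every point of its domain that lies in an inactive tile.

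*Step 5: filling.* Define $f:\mathbb H\to\mathbb H$ as follows.

* On $E$, put $f=\hat h$.
* On inactive tiles, put $f=\mathrm{id}$.
* On each active tile $\delta_r(\gamma Q)$ not contained in $\Gamma Y_0$, fill in $\hat h$ by Lemma 4. Use the identification $\delta_rL_\gamma$ with $Q$, and the same auxiliary choices for every tile.

Then $f=\hat h$ near $E$, so $f$ is locally an admissible embedding everywhere. It commutes with $\Gamma$ and is the identity outside $Y$.

Since $\Gamma\backslash Y$ is compact and $\Gamma$ acts by isometries, $\|f\|$ is finite and $f$ depends canonically on $h$ in the uniform topology. In particular, $f$ is a proper local homeomorphism of $\mathbb H$. It is therefore a covering map, and hence a homeomorphism. It is admissible and supported in $S$.

Choose a fixed neighbourhood $U'\subset U$ of $\sigma$ that meets only tiles meeting $\sigma$ and satisfies $U'\cap\{\nu\ge1-2\kappa\}\subset A$. On $U'\cap Y\subset Y_0$ we have $f=h$. On $U'\setminus Y$ both maps are the identity. Thus $f=h$ on $U'$.

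*Step 6: cutting off.* We have $\delta_tS\subset S$ for $t\le1$. The set $\sigma\cap S$ is a compact subset of $\sigma\setminus\partial\sigma$, so $\sigma(\eta)\cap S(\eta)\subset O$ for small $\eta$. Lemma 5 with $K=\sigma$ now gives $g$. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

We prove the theorem for all admissible embeddings. Choose compact sets $K_i\subset B_i$ covering $K$. Suppose that $g_1,\dots,g_{i-1}$ have been constructed and that
$$h'=g_{i-1}^{-1}\cdots g_1^{-1}h$$
is the identity on a fixed open neighbourhood $A_0$ of $Z_0=K_1\cup\dots\cup K_{i-1}$.

In the chart $B_i$, choose linear coordinates whose differentials are all nonzero on $\partial_z$. Take a cubical grid in these coordinates. No cell of positive codimension has a vertical line in its affine span.

Consider the finite complex formed by the cubes meeting $K_i$ and their faces. For a sufficiently fine grid, it lies in $B_i$, and each of its cells that meets $Z_0$ lies in $A_0$. The cells contained in $A_0$ form a subcomplex. We treat the remaining cells in order of increasing dimension.

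Let $\sigma$ be the next cell. Let $Z$ be the union of $Z_0$, that subcomplex, and the cells already treated. Then $Z\cap\sigma=\partial\sigma$. Inductively, the current map $h'$ is the identity on a fixed neighbourhood of $Z$.

There is a canonical admissible homeomorphism $g$, supported in a fixed compact subset of $B_i\setminus Z$, that equals $h'$ on a fixed neighbourhood of $\sigma$:

* If $\dim\sigma\le2n$, apply Proposition 6 to the restriction of $h'$ to a relatively compact neighbourhood of $\sigma$ in $B_i$, with $O=B_i\setminus Z$.
* If $\dim\sigma=2n+1$, then $h'(\sigma)=\sigma$ by Jordan–Brouwer separation in the chart. Take $g=h'$ on $\sigma$ and the identity elsewhere.

Replace $h'$ by $g^{-1}h'$. This is the identity on a fixed neighbourhood of $Z\cup\sigma$, so the induction continues.

Let $g_i$ be the product, in order, of the finitely many maps $g$ obtained in $B_i$. By Lemma 2, $g_i\in G(B_i)$. This completes the induction on $i$. Only finitely many canonical constructions occur, so all are defined on one neighbourhood of the inclusion. ∎

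**Corollary 7.** *Near any point $x$, a $C^0$-contact embedding $f$ has the form $\varphi g$, where $\varphi$ is a smooth contact embedding and $g\in G(B)$ for a box $B\ni x$.*

*Proof.* Let contact embeddings $f_k$ converge to $f$ near $x$. On a small box, $f_k^{-1}f$ converges to the inclusion. Apply Theorem A to it, with $K=\{x\}$ and $k$ large. ∎

Thus local rigidity statements for compactly supported contact homeomorphisms of one box hold for all $C^0$-contact embeddings of all contact manifolds.

### Proof of Theorem B

Apply Theorem A with $U=K=M$.

**(1) and (2).** Every $h\in\mathcal H(M)$ near the identity is a product of elements of the groups $G(B_i)$. So $G(M)$ is an open subgroup. It is connected, being the closure of a connected group. This proves (2).

Using the dilations of the box $B_i$ in the $i$-th factor, put
$$h_t=\prod_{i=1}^N\delta_t\,g_i(h)\,\delta_t^{-1}\quad(0<t\le1),\qquad h_0=\mathrm{id}.$$
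This Alexander isotopy lies in $G(M)$. It is jointly continuous in $(h,t)$, including at $t=0$, where the supports shrink to points. It satisfies $h_1=h$ and is constant when $h=\mathrm{id}$. By compactness of $[0,1]$, it contracts a sufficiently small neighbourhood of the identity inside any prescribed one. This proves (1).

**(3).** With fragmentation available, the classical argument of Anderson and Epstein applies. A connected group is generated by any neighbourhood of the identity, so the groups $G(B_i)$ generate $G(M)$.

Let $\mathcal K$ be a normal subgroup containing some $f\ne\mathrm{id}$. Choose a box $B$ with $f(B)\cap B=\emptyset$. For $a,b\in G(B)$,
$$[a,b]=[[a,f],b]\in\mathcal K.$$
Choose a small ball $O\Subset B$ whose images under $\delta_{2^{-j}}$, $j\ge0$, are pairwise disjoint. For $g\in G(O)$, the infinite product
$$\hat g=\prod_{j\ge0}\delta_{2^{-j}}\,g\,\delta_{2^{-j}}^{-1}$$
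is a homeomorphism, and it lies in $G(B)$ by $(*)$. Choose $\theta\in\mathrm{Cont}_0(B)$ equal to $\delta_{1/2}$ on all these images of $O$. Then $g=[\hat g,\theta]\in\mathcal K$.

Finally, cut-off dilations and transitivity conjugate every element of $G(B_i)$ into $G(O)$ by an element of $\mathrm{Cont}_0(M)$. Hence $\mathcal K=G(M)$.

**(4).** We claim that, given $\varepsilon>0$, every $h\in\mathcal H(M)$ sufficiently close to the identity is a limit of endpoints of smooth contact isotopies that start at the identity and stay $\varepsilon$-close to it.

Indeed, as $t$ decreases from $1$ to $0$, the path
$$\prod_i g_i(h)\,\delta_t\,g_i(h)^{-1}\delta_t^{-1}$$
runs from the identity to $h$. It is uniformly small when $h$ is small. Replacing each $g_i(h)$ by a smooth approximation in $\mathrm{Cont}_0(B_i)$ changes the path arbitrarily little, uniformly in $t$. Stopping at a small $t>0$ proves the claim.

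For large $k$, apply the claim to $\Phi\Phi_k^{-1}$ with bound $\varepsilon/4$. Choose the endpoint $\varphi$ so that the claim applies to $\Phi(\varphi\Phi_k)^{-1}$ with bound $\varepsilon/8$. Continue in this way and concatenate, making each isotopy stationary near its ends. The resulting isotopy has the required properties. ∎

## 7. Proof of Theorem C

A *formal Legendrian isotopy* between Legendrian embeddings $f_0,f_1:\Lambda\to M$ consists of a smooth isotopy $f_t$ and bundle monomorphisms $F_{t,r}:T\Lambda\to TM$ over $f_t$, for $(t,r)\in[0,1]^2$. One requires that $F_{t,r}=df_t$ when $r=0$ or $t\in\{0,1\}$, and that $F_{t,1}$ has Lagrangian image in the contact distribution $\xi$.

We use two results for closed connected Legendrians of dimension at least two ([Mu]; see also [CE, Chapter 7]).

* **(M1)** A Legendrian can be modified inside any neighbourhood of one of its points to become loose, without changing its formal isotopy class.
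* **(M2)** Formally isotopic loose Legendrian embeddings are isotopic through Legendrian embeddings.

Looseness means the existence of a loose chart. Such a chart can be shrunk so that its closure is compact and misses some point of the Legendrian.

By [DRS, Theorem A], $\Lambda'=\Phi(\Lambda)$ is Legendrian. Since $\Phi^{-1}$ is also a contact homeomorphism, it suffices to assume that $\Lambda'$ is loose and prove that $\Lambda$ is. We will show that the modification (M1), performed away from the preimage of a loose chart of $\Lambda'$, does not change the Legendrian isotopy class of $\Lambda$.

Choose a loose chart $R$ for $\Lambda'$ and a small ball $D$ about a point of $\Lambda$, with $\Phi(\overline D)\cap\overline R=\emptyset$.

**Step 1: modifying a whole neighbourhood.** Apply (M1) in a smaller ball inside $D$. By the relative Legendrian neighbourhood theorem, the modified embedding extends to a coorientation-preserving contact embedding $s:N\to M$ of a neighbourhood of $\Lambda$, with
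$$s=\mathrm{id}\text{ on }N\setminus D,\qquad s(N\cap D)\subset D,\qquad s(\Lambda)\text{ loose}.\tag{6}$$

We claim that, after shrinking $N$, the restriction $s|_L$ is formally isotopic to the inclusion for *every* Legendrian $L\subset N$.

Let $(f_t,F_{t,r})$ be the formal isotopy from (M1). Call a linear isomorphism of tangent spaces *contact* if it preserves the cooriented hyperplane $\xi$ and its symplectic form up to a positive factor. The contact extensions of a Lagrangian monomorphism form a contractible space. So $F_{t,1}$ extends to a path of contact isomorphisms $\hat F_{t,1}$ on $TM|_\Lambda$, running from the identity to $ds$.

Put $\hat F_{0,r}=\mathrm{id}$ and $\hat F_{1,r}=ds$. This defines $\hat F$ on three sides of the square. Restriction from isomorphisms to monomorphisms is a fibration, so homotopy lifting gives isomorphisms $\hat F_{t,r}$ extending $F_{t,r}$ over the whole square.

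The tubular neighbourhood theorem now gives a smooth isotopy $\hat f_t$ of a smaller $N$, from the inclusion to $s$, with derivative $\hat F_{t,0}$ along $\Lambda$. Shrink $N$ again and extend $\hat F$ over it, keeping it contact for $r=1$ and equal to $d\hat f_t$ on the other three sides. Restricting these data to $L$ proves the claim.

**Step 2: nested neighbourhoods.** Let contactomorphisms $\Phi_k$ converge to $\Phi$. Choose a fibrewise convex one-jet neighbourhood $N'\Subset\Phi(N)$ of $\Lambda'$. For large $k$, put
$$L=\Phi_k^{-1}(\Lambda'),\qquad N_L=\Phi_k^{-1}(N').$$
Then
$$\Lambda\subset N_L\subset N,\qquad\Phi_k^{-1}(R)\cap D=\emptyset.$$
By (6), $L$ and $s(L)$ agree outside $D$. Thus $\Phi_k^{-1}(R)$ is a loose chart for both. Step 1, (M2) and smooth contact isotopy extension give $\psi\in\mathrm{Cont}_0(M)$ such that $e=\psi s$ fixes $L$ pointwise.

**Step 3: returning to $\Lambda$.** View $N_L$ inside $J^1L$, and let $\mu_t(x,y,z)=(x,ty,tz)$ be the contact fibre scaling. Near $L$, the family $\mu_t^{-1}e\mu_t$ extends smoothly to $t=0$. Its limit is a fibrewise linear, coorientation-preserving contactomorphism covering the identity of $L$. The contact condition forces the limit to have the form
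$$(x,y,z)\longmapsto\bigl(x,\ a(x)y+z\,da_x,\ a(x)z\bigr),\qquad a>0.$$
Interpolate linearly from $a$ to $1$. This shows that, on some neighbourhood $N''$ of $L$, the map $e$ is isotopic to the inclusion through contact embeddings into $N_L$.

Choose $t>0$ such that $\Lambda_*=\mu_t(\Lambda)\subset N''$. Scaling is a Legendrian isotopy from $\Lambda$ to $\Lambda_*$ within $N_L$, and hence within the domain of $s$. Writing $\simeq$ for Legendrian isotopy in $M$, we obtain
$$s(\Lambda)\simeq s(\Lambda_*)\simeq e(\Lambda_*)\simeq\Lambda_*\simeq\Lambda.$$
Since $s(\Lambda)$ is loose, so is $\Lambda$. ∎

## References

* **[AIKL]** T. Asano, Y. Ike, C. Kuo, W. Li, *$C^0$-rigidity of Legendrians and coisotropics via sheaf quantization*, preprint, 2025.
* **[Ba]** A. Banyaga, *The Structure of Classical Diffeomorphism Groups*, Kluwer, 1997.
* **[CE]** K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and Back*, AMS, 2012.
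* **[DRS]** G. Dimitroglou Rizell, M. G. Sullivan, *$C^0$-limits of Legendrians and positive loops*, arXiv, 2022.
* **[EK]** R. D. Edwards, R. C. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971).
* **[EM]** Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, AMS, 2002.
* **[G]** M. Gromov, *Partial Differential Relations*, Springer, 1986.
* **[Mu]** E. Murphy, *Loose Legendrian embeddings in high dimensional contact manifolds*, arXiv:1201.2245.
* **[Si]** L. C. Siebenmann, *Deformation of homeomorphisms on stratified sets*, Comment. Math. Helv. 47 (1972).
* **[SS]** B. Serraille, V. Stojisavljević, *On certain $C^0$-aspects of contactomorphism groups*, preprint, 2024.
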